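# Optimal Inapproximability of Promise Equations with Almost No Errors

Claude

*Autonomous unpublished manuscript*

## Abstract

Gaussian elimination solves a satisfiable system of linear equations. Håstad proved that if a small constant fraction of the equations may be wrong, then beating the random assignment is NP-hard. We determine how many wrong equations this takes. For all constants $\gamma,\delta>0$, given $m$ equations with three variables each over a nontrivial finite group $G$, it is NP-hard to satisfy a $(1/|G|+\delta)$-fraction of them even if all but $m^\gamma$ can be satisfied. Over Abelian groups, $m^\gamma$ cannot be replaced by $m^{o(1)}$ unless NP has subexponential-time algorithms. The theorem holds for all the promise templates of Butti, Larrauri, and Živný. It implies that, for every CSP of unbounded width, the minimum number of violated constraints is NP-hard to approximate within $m^{1-\gamma}$.

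## 1 Introduction

The PCP theorem [AS98, ALMSS98] shows that many constraint satisfaction problems (CSPs) are hard even to approximate. One of its most widely used refinements concerns 3-LIN, the problem of solving linear equations with three variables each. Over $\mathbb Z_2$, a random assignment satisfies half of the equations. Håstad [Hås01] showed that satisfying a $(1/2+\delta)$-fraction is NP-hard even when a $(1-\varepsilon)$-fraction can be satisfied. He proved the analogue for all finite Abelian groups, and Engebretsen, Holmerin, and Russell [EHR04] proved it for all finite groups. Butti, Larrauri, and Živný [BLŽ25] extended it to *promise* equations, where the good assignment lives in one group and the algorithm answers in another.

These theorems allow a constant fraction of errors. Over an Abelian group some errors are necessary: an instance with $m$ equations and $E$ errors can be solved in time $m^{E+O(1)}$ by guessing the errors. This leaves a wide range in which to look for the onset of hardness. To our knowledge, the best previous result with optimal soundness under polynomial-time reductions is due to Harsha, Khot, Lee, and Thiruvenkatachari [HKLT19]. They allow $m/(\log m)^c$ errors over $\mathbb Z_2$, for any constant $c$, using a randomised reduction.

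In this work we show that the problem is already as hard as possible at the bottom of the range.

**Theorem** (Main theorem, informal statement). *Let $G_1,G_2$ be finite groups and let $\varphi$ be a homomorphism from a subgroup of $G_1$ onto a nontrivial subgroup $H_2$ of $G_2$. Let $\gamma,\delta>0$. Given $m$ three-variable equations of which all but $m^\gamma$ can be satisfied over $G_1$, it is NP-hard to satisfy a $(1/|H_2|+\delta)$-fraction of them over $G_2$, with the constants read through $\varphi$.*

The precise statement is Theorem 3.1. We believe it is new for $G_1=G_2=\mathbb Z_2$ as well. It gives a dichotomy for all finite-domain CSPs (Theorem 3.3): either $o(m)$ errors can be tolerated in polynomial time, or $m^\gamma$ errors already make a constant gap NP-hard.

The usual proofs add random noise to a long code, and this noise is what creates a constant fraction of errors. Our reduction has no such noise. Its errors are the nonzero entries of a very sparse solution to an algebraic system. We turn that system into three-variable equations by linear operations only, while increasing its size $N$ to no more than $N^{1+\gamma}$. The last step, which passes to arbitrary groups, needs Fourier analysis only over an Abelian group.

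**Related work.** Khot and Ponnuswami [KP06] showed that minimising the number of violated equations in 3-LIN is hard within $2^{\Omega(\sqrt{\log m})}$ under quasi-polynomial reductions. Berman and Karpinski [BK02] gave an $O(m/\log m)$-approximation. Bhangale and Khot [BK21] settled exactly satisfiable equations over non-Abelian groups, where the threshold is $1/|[G,G]|$. The proof of the Unique Games Conjecture [OAI26b] concerns a constant fraction of errors.

The closest recent work is on the nearest codeword problem, where equations may be arbitrarily long. OpenAI [OAI26a] obtained polynomial-factor NP-hardness using power sums, and Song [Son26] reached the factor $n^{1-\varepsilon}$. Our first step, Proposition 5.1, also uses power sums. For modulus $2$ it implies Song's nearest codeword bound, for which we claim no novelty. We need a version that works for every modulus, excludes all nonzero multiples of the right-hand side, and has an almost-linear-size description by short equations. Passing from long equations to 3-LIN with standard tools raises the size to a power, and so loses the optimal exponent.

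Our PCP follows the architecture of the almost-linear-size constructions of Moshkovitz and Raz [MR10] and Dinur and Harsha [DH13]. Linear projections were used for 3-LIN in [KP06, HKLT19]. We prove the components we need because they must be linear over $\mathbb Z_r$ for composite $r$. Further credits appear in Section 3.2. Unlike [HKLT19], we treat only constant $\delta$.

**Paper structure.** Section 2 fixes notation. Section 3 states the results, describes the reduction to group equations, and outlines the proof. Section 4 analyses that reduction, and Section 5 constructs the Label Cover instances it starts from. Section 6 treats general CSPs. Two auxiliary lemmas are proved in the appendices.

## 2 Background

We write $[n]=\{0,\dots,n-1\}$, and $\llbracket\cdot\rrbracket$ for the Iverson bracket. All reductions are deterministic and start from a 3-CNF formula with $s$ variables and $O(s^3)$ clauses. By padding, $s$ is as large as we like.

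**Promise equations.** Following [BLŽ25], a *template* $(G_1,G_2,\varphi)$ consists of two finite groups and a homomorphism $\varphi$ from a subgroup $H_1\le G_1$ onto a subgroup $H_2\le G_2$, which extends to a homomorphism $G_1\to G_2$. An *instance* is a list of equations $xyz=h$, repetitions allowed, where $x,y,z$ are distinct variables and $h\in H_1$. Over $G_2$ the right-hand side is read as $\varphi(h)$. These instances are a special case of those in [BLŽ25]. Ordinary equations over $G$ correspond to $(G,G,\mathrm{id})$.

**Linear systems.** Let $Ax=b$ be a system over $\mathbb Z_r$ and let $c\in\mathbb Z_r$. A *$c$-solution* is a vector $x$ with $Ax=cb$. The *size* of a system is its total number of variables, equations and nonzero coefficients. Introducing partial sums makes every equation involve at most three variables, at a constant-factor cost in size.

**Linear Label Cover.** An instance $\Psi$ over $\mathbb Z_r$ is a bipartite multigraph on $U\sqcup V$ with a probability distribution on its edges. Each vertex $w$ has a set $X_w$ of variables, each $u\in U$ has a linear system on $X_u$, and each edge $uv$ identifies $X_v$ with a subset of $X_u$. The *width* of $\Psi$ is $\max_w|X_w|$.

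A *$c$-labelling* gives every $v\in V$ an element of $\mathbb Z_r^{X_v}$, and gives some vertices $u\in U$ a $c$-solution of their system. It satisfies the edge $uv$ if $u$ is labelled and its label restricts to that of $v$. Let $\operatorname{val}_c(\Psi)$ be the largest weight of edges satisfied by a $c$-labelling.

**Fourier analysis.** For a finite $\mathbb Z_r$-module $M$, let $M^*=\operatorname{Hom}(M,\mathbb Z_r)$. Put $\chi(j)=e^{2\pi ij/r}$. The characters of $M^*$ are the functions $\ell\mapsto\chi(\ell(\xi))$, one for each $\xi\in M$. Two distinct elements of $M$ are separated by at least half of the forms in $M^*$.

**Galois rings.** The Galois ring of degree $g$ over $\mathbb Z_{p^e}$ is a local ring, free of rank $g$ over $\mathbb Z_{p^e}$, with residue field $\mathbb F_{p^g}$. Its *Teichmüller elements*, the solutions of $\alpha^{p^g}=\alpha$, represent the residue classes, so their differences are units. The power $\alpha^{p^{e-1}}$ of any element is Teichmüller and depends only on $\alpha$ modulo $p$. The Frobenius automorphism $\sigma$ has order $g$, has fixed ring $\mathbb Z_{p^e}$, and raises Teichmüller elements to the power $p$. For fixed $p^e$, the ring can be constructed in time polynomial in $g$ [Sho90].

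**Standard tools.** We use the following two facts and one easy lemma.

**Fact 2.1** (see [AB09, Chapter 21]). *There is a constant $d_0$ such that, for every $N$, one can construct in polynomial time a $d_0$-regular multigraph on $N$ vertices whose nontrivial normalised eigenvalues have absolute value at most $1/2$.*

**Fact 2.2** ([BLR93]). *If $F:M^*\to\mathbb Z_r$ violates $F(\ell)+F(\ell')=F(\ell+\ell')$ on a fraction $\nu<1/6$ of the pairs, then for some $\xi\in M$ we have $F(\ell)=\ell(\xi)$ on all but a $2\nu$-fraction of the forms $\ell$.*

**Lemma 2.3.** *For all $r$ and $\varepsilon>0$ there is $t$ such that, given $A$, one can construct in time $A^{O_{r,\varepsilon}(1)}$ a family of linear maps $H_\rho:\mathbb Z_r^A\to\mathbb Z_r^t$ with $\Pr_\rho[H_\rho z=0]\le\varepsilon$ for every $z\ne0$.*

*Proof.* For each prime $p\mid r$, take a linear code over $\mathbb F_p$ of dimension $A$, polynomial length and relative distance at least $1/4$, and lift its coordinate functionals to $\mathbb Z$. Let $H_\rho$ consist of $O(\log(1/\varepsilon))$ independent random functionals for each $p$. If $z\ne0$, then $z\equiv p^jz'\pmod{p^e}$ for some prime power $p^e\mid r$, some $j<e$ and some $z'\not\equiv0\pmod p$. A functional that is nonzero on $z'$ modulo $p$ is nonzero on $z$. ∎

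## 3 Overview of Results

**Theorem 3.1 (Main).** *Let $(G_1,G_2,\varphi)$ be a template with $|H_2|\ge2$, and let $\gamma,\delta>0$. There is a polynomial-time reduction from 3-SAT to instances of this template such that, if $m$ denotes the number of equations:*

1. *if the formula is satisfiable, some assignment over $G_1$ violates at most $m^\gamma$ equations;*
2. *otherwise, every assignment over $G_2$ satisfies at most $(1/|H_2|+\delta)m$ equations.*

The soundness is optimal, since a uniformly random assignment over $H_2$ satisfies each equation with probability $1/|H_2|$. When $G_1$ is Abelian, the completeness is optimal too. Guessing the errors decides the problem in time $m^{E+O(1)}$, so hardness with $E=m^{o(1)}$ would put NP in deterministic time $2^{n^{o(1)}}$.

Comparing the numbers of violated equations in the two cases gives the following. Over $\mathbb Z_2$ it matches the exponent of the algorithm in [BK02].

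**Corollary 3.2.** *Over any nontrivial finite group, and for every $\gamma>0$, the minimum number of violated equations in 3-LIN is NP-hard to approximate within $m^{1-\gamma}$.*

The same phenomenon occurs in every CSP that local consistency does not solve.

**Theorem 3.3.** *Let $\Gamma$ be a finite relational structure. For $0<\gamma,\eta<1$, consider the problem of distinguishing instances of $\operatorname{CSP}(\Gamma)$ with $m$ constraints in which some assignment violates at most $m^\gamma$ constraints from those in which every assignment violates at least $\eta m$.*

1. *If $\Gamma$ has bounded width, the problem is in P for all $\gamma,\eta$.*
2. *Otherwise there is $\eta>0$ for which it is NP-hard for every $\gamma$.*

The first item is due to Barto and Kozik [BK16]. The second is new. Both Theorem 3.1 and the second item rest on the following PCP theorem.

**Theorem 3.4.** *Let $r\ge2$ and $\gamma,\delta>0$. There is a polynomial-time reduction from 3-SAT that outputs an integer $N\ge s$ and a Linear Label Cover instance $\Psi$ over $\mathbb Z_r$, of constant width and with at most $N$ edges, such that:*

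1. *if the formula is satisfiable, then $\operatorname{val}_1(\Psi)\ge1-N^{\gamma-1}$;*
2. *otherwise, $\operatorname{val}_c(\Psi)\le\delta$ for every $c\ne0$.*

### 3.1 Reduction

Fix a template, put $r=|G_1|$, and let $\Psi$ be a Linear Label Cover instance over $\mathbb Z_r$. For $u\in U$, let $D_u$ be the set of $1$-solutions of its system. For $v\in V$, let $D_v=\mathbb Z_r^{X_v}$. Each edge gives a restriction map $\pi:D_u\to D_v$.

We fold as in [BLŽ25]. Choose a representative of each coset $H_1a$ in $G_1^{D_v}$, and write the representative of $H_1a$ as $a^\dagger=h_aa$ with $h_a\in H_1$. The weighted system $\Phi_\Psi$ has a variable $x_{v,a^\dagger}$ for each representative, and variables $y_{u,b}$ and $z_{u,b}$ for each $b\in G_1^{D_u}$. A random equation is obtained by sampling an edge $uv$ and uniform $a\in G_1^{D_v}$, $b\in G_1^{D_u}$, and writing

$$x_{v,a^\dagger}\;y_{u,b}\;z_{u,(a\circ\pi)b}=h_a. \tag{1}$$

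**Theorem 3.5 (Completeness).** *Some assignment over $G_1$ satisfies weight at least $\operatorname{val}_1(\Psi)$ of $\Phi_\Psi$.*

**Theorem 3.6 (Soundness).** *If some assignment over $G_2$ satisfies weight at least $1/|H_2|+\delta$ of $\Phi_\Psi$, then $\operatorname{val}_c(\Psi)\ge\delta^2/(r|G_2|^4)$ for some $c\ne0$.*

### 3.2 Proof Outline

To prove Theorem 3.6, we find an element $h\in H_1$ whose action the assignment detects. We then expand the assignment over the Abelian group of functions $h^\ell$, where $\ell$ is an affine form in the label. The Fourier coefficients are indexed by $c$-solutions. We can ensure $c\ne0$ but not $c=1$, which is why Theorem 3.4 excludes every nonzero $c$.

Theorem 3.4 has four steps.

First, we encode a satisfying assignment as a ring element $\omega$, and write the sequence $1,\omega,\omega^2,\dots$ as the moments of a very sparse vector. Conversely, the moments of any moderately sparse vector satisfy a linear recurrence, whose roots reveal a satisfying assignment. Besides the power sums of [OAI26a], this uses the substitution $W_i=Z^{T^i}$ from Parvaresh–Vardy codes and expanders [PV05, GUV09], and the Frobenius relation between BCH syndromes.

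Second, we route the system onto the lines of a grid of large constant dimension $k$, as is standard for short PCPs [PS94].

Third, we encode the grid by polynomials in roots of unity and test them on planes, in a constant number of directions. The analysis adapts the consistency-graph argument of Raz and Safra [RS97].

Fourth, we make the labels of constant size by the composition of [DH13]. The inner verifier combines a linear version of Dinur's assignment tester [Din07] with direct product decoding in the style of [DG08, IKW12].

The grid has $n^k$ points, and composition costs a factor $n^b$ with $b$ independent of $k$. Taking $k$ large gives the exponent $\gamma$.

## 4 Proof of Theorem 3.1

### 4.1 Completeness

*Proof of Theorem 3.5.* Take an optimal $1$-labelling $(d_w)$. Set $x_{v,a^\dagger}=a^\dagger(d_v)$. For labelled $u$, set $y_{u,b}=b(d_u)$ and $z_{u,b}=b(d_u)^{-1}$. The left side of (1) is then $h_a\,a(d_v)\,a(\pi d_u)^{-1}$, which equals $h_a$ on every satisfied edge. ∎

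### 4.2 Soundness

*Proof of Theorem 3.6.* Put $A_v(a)=\varphi(h_a)^{-1}x_{v,a^\dagger}$, $B_u(b)=y_{u,b}$ and $C_u(b)=z_{u,b}^{-1}$. Then $A_v(ha)=\varphi(h)A_v(a)$ for $h\in H_1$. Writing $b'=(a\circ\pi)b$, define

$$p(h)=\Pr[A_v(a)B_u(b)=C_u(hb')].$$

The satisfied weight is $p(1)$. Substituting $h^{-1}a$ for $a$ gives

$$p(h)=\Pr[\varphi(h)^{-1}A_v(a)B_u(b)=C_u(b')].$$

Since $\varphi(h)$ is uniform on $H_2$ when $h$ is uniform on $H_1$, the average of $p(h)$ is at most $1/|H_2|$. Fix $h$ with $p(1)-p(h)\ge\delta$.

Split this difference according to the values $g$ of $A_v(a)$ and $g'$ of $B_u(b)$. For some $g,g'$, the functions

$$F_v(a)=\llbracket A_v(a)=g\rrbracket,\qquad \Gamma_u(b)=\llbracket C_u(b)=gg'\rrbracket-\llbracket C_u(hb)=gg'\rrbracket$$

satisfy

$$\mathbb E\big[F_v(a)\,\llbracket B_u(b)=g'\rrbracket\,\Gamma_u(b')\big]\ge\delta/|G_2|^2. \tag{2}$$

Let $M_u$ be the module of pairs $(d,c)$ in which $d$ is a $c$-solution at $u$, and let $M_v=D_v\times\mathbb Z_r$. Extend $\pi$ by $\pi(d,c)=(\pi d,c)$. For a vertex $w$ and $\ell\in M_w^*$, let $h^\ell\in G_1^{D_w}$ be the function $d\mapsto h^{\ell(d,1)}$. This is well defined because $h^r=1$, and $h^{\ell+\ell'}=h^\ell h^{\ell'}$. Expand

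$$F_v(h^\ell a)=\sum_{\xi\in M_v}\widehat F_{v,a}(\xi)\chi(\ell(\xi)),\qquad \Gamma_u(h^\ell b)=\sum_{\xi\in M_u}\widehat\Gamma_{u,b}(\xi)\chi(\ell(\xi)).$$

By Parseval's identity, the squared absolute values of the coefficients sum to at most $1$ in each expansion.

In (2), replace $a$ by $h^\ell a$ for a uniform $\ell\in M_v^*$. This replaces $b'$ by $h^{\ell\circ\pi}b'$. Averaging over $\ell$ first and applying Cauchy–Schwarz gives

$$\frac{\delta^2}{|G_2|^4}\le\mathbb E\,\Big|\sum_{\xi\in M_u}\overline{\widehat F_{v,a}(\pi\xi)}\;\widehat\Gamma_{u,b'}(\xi)\Big|^2 .$$

Given the edge, $a$ and $b'$ are independent and uniform. Replacing $b'$ by $h^{\ell'}b'$, with $\ell'\in M_u^*$, multiplies $\widehat\Gamma_{u,b'}(\xi)$ by $\chi(\ell'(\xi))$. Hence the cross terms average to zero, and

$$\frac{\delta^2}{|G_2|^4}\le\mathbb E_{uv}\sum_{\xi\in M_u}\mathbb E_a|\widehat F_{v,a}(\pi\xi)|^2\cdot\mathbb E_b|\widehat\Gamma_{u,b}(\xi)|^2. \tag{3}$$

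The constant function $h$ equals $h^\lambda$ for the form $\lambda(d,c)=c$. By the definition of $\Gamma_u$, the coefficient $\widehat\Gamma_{u,b}(d,c)$ therefore has the factor $1-\chi(c)$, and vanishes when $c=0$. So some $c\ne0$ contributes at least $\delta^2/(r|G_2|^4)$ to (3).

Label $u$ by $d$ with probability $\mathbb E_b|\widehat\Gamma_{u,b}(d,c)|^2$. Independently, label $v$ by $d$ with probability $\mathbb E_a|\widehat F_{v,a}(d,c)|^2$. Use any remaining probability arbitrarily. The expected weight satisfied by this $c$-labelling is at least the contribution of $c$ to (3). ∎

### 4.3 Removing the Weights

*Proof of Theorem 3.1.* Assume $\gamma,\delta<1/2$. Apply Theorem 3.4 with $r=|G_1|$, exponent $\gamma/2$, and soundness below $\delta^2/(r|G_2|^4)$. The width is constant, so $\Phi_\Psi$ has at most $CN$ equations for a constant $C$.

Put $M=\lceil CN/\delta\rceil$, and replace an equation of weight $w$ by $\lfloor wM\rfloor$ copies. Then $(1-\delta)M\le m\le M$. In the satisfiable case, Theorem 3.5 gives an assignment violating at most $MN^{\gamma/2-1}\le m^\gamma$ copies. Otherwise, by Theorem 3.6, every assignment satisfies at most $(1/|H_2|+\delta)m/(1-\delta)$ copies. Rescaling $\delta$ finishes the proof. ∎

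## 5 Proof of Theorem 3.4

### 5.1 Sparse Solutions

**Proposition 5.1.** *Fix $r\ge2$ and a sufficiently large constant $d$, and put $T=s^d$. In polynomial time one can construct a system over $\mathbb Z_r$ of size at most $T^{d+5}$, with at most three variables per equation and with some variables marked, such that:*

1. *if the formula is satisfiable, some $1$-solution has at most $T^3$ nonzero marked variables;*
2. *otherwise, every $c$-solution with $c\ne0$ has at least $T^d$ nonzero marked variables.*

*Proof.* We first treat $r=p^e$.

*The system.* Put $K=T^d$, $P=p^{e-1}$ and $J=(2p+1)eT$. Let $q=p^f$ be the least power of $p$ exceeding $PsdJ$, so $q=O(sT)$. Let $O$ be the Galois ring of degree $g=fs$, with basis $\beta_1,\dots,\beta_g$ over $\mathbb Z_r$. Let $O_0$ be its Galois subring of degree $f$, and let $\Lambda$ be the set of the $q$ Teichmüller elements of $O_0$.

An element of $\mathbb Z_r$ encodes *true* if it is a unit and *false* otherwise. An element $\sum u_i\beta_i$ of $O$ thus encodes a truth assignment through $u_1,\dots,u_s$. For $j=(j_0,\dots,j_{d-1})\in\{0,\dots,J\}^d$, write $\langle j\rangle=\sum j_iT^i$ and $W^j=\prod W_i^{j_i}$, with $0^0=1$.

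We use three kinds of indices $\nu$:

- the symbol $\emptyset$;
- pairs $(C,a)$, where $C$ is a clause and $a$ gives its variables values in $\mathbb Z_r$ that encode a satisfying assignment of $C$;
- triples $(C,a,i)$ with $1\le i\le g$.

For each $\nu$ there are $O$-valued unknowns $x^\nu(W)$ for $W\in\Lambda^d$, and $S^\nu_t$ for $0\le t\le\langle(J,\dots,J)\rangle$. Each stands for $g$ variables over $\mathbb Z_r$, and those of the $x^\nu(W)$ are marked. We impose the following $\mathbb Z_r$-linear equations whenever the subscripts are in range:

$$\begin{aligned}
&\text{(a)}\ \ S^\nu_{\langle j\rangle}=\textstyle\sum_W x^\nu(W)W^j, &&\text{(b)}\ \ S^\nu_{pt}=\sigma(S^\nu_t),\\
&\text{(c)}\ \ S^\emptyset_t=\textstyle\sum_aS^{C,a}_t\ \text{ for each }C, &&\text{(d)}\ \ S^{C,a}_{t+1}=\textstyle\sum_i\beta_iS^{C,a,i}_t,\\
&\text{(e)}\ \ S^{C,a,i}_t=a_iS^{C,a}_t\ \text{ for each variable $i$ of }C,\quad &&\text{(f)}\ \ S^\emptyset_0=1.
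\end{aligned}$$

We compute the sums in (a) one coordinate of $W$ at a time, using auxiliary unknowns. Since $J<q$, this takes $d$ rounds of at most $q^d$ sums with $q$ terms each. The total size is at most $q^{d+1}s^{O(1)}$, with an absolute exponent of $s$. For large $d$ this is $O(T^{d+4})$.

*Completeness.* Choose a Teichmüller element $\omega=\sum u_i\beta_i$ that encodes a satisfying assignment. Choose $\theta\in O$ whose residue generates $\mathbb F_{q^s}$ over $\mathbb F_q$. For each $i<d$, let $\omega_i$ be the Teichmüller element with $\omega_i^P=\omega^{T^i}$. Take $f_i\in O_0[Y]$ of degree less than $s$ with $f_i(\theta)\equiv\omega_i\pmod p$. Then $f_i(\theta)^P=\omega^{T^i}$, and $f_i(y)^P\in\Lambda$ for all $y\in\Lambda$.

The polynomial $\prod_if_i^{Pj_i}$ has degree less than $q$. If $L_y$ denote the Lagrange polynomials for the nodes $\Lambda$, then

$$\omega^{\langle j\rangle}=\sum_{y\in\Lambda}L_y(\theta)\prod_i\big(f_i(y)^P\big)^{j_i}.$$

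Hence there is $\lambda:\Lambda^d\to O$, with at most $q$ nonzero values, such that $\sum_W\lambda(W)W^j=\omega^{\langle j\rangle}$ for all $j$.

Put $n_\emptyset=1$, $n_{C,a}=\llbracket a\text{ agrees with }u\text{ on }C\rrbracket$ and $n_{C,a,i}=u_in_{C,a}$. Then $x^\nu=n_\nu\lambda$ and $S_t^\nu=n_\nu\omega^t$ satisfy (a)–(f). The number of nonzero marked variables is at most $qs^{O(1)}=o(T^3)$.

*Soundness.* Consider a $c$-solution, with $c\ne0$, in which fewer than $K$ points $W$ lie in the support of some $x^\nu$. We show that the formula is satisfiable.

By counting dimensions, some nonzero polynomial over $\mathbb F_q$ with individual degrees below $T$ vanishes at the residues of these points. Its monomials $W^j$ have distinct values $\langle j\rangle$. Scale it so that the one with the largest value has coefficient $1$, and lift it to a polynomial $R_1$ over $O_0$ with the same monomials. Then $R=R_1^e$ vanishes at the points themselves. Moreover

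$$\varrho(Z)=R(Z,Z^T,\dots,Z^{T^{d-1}})=\sum_l\varrho_lZ^l$$

is monic, of degree $D<eK$.

Every $t\le2peK$ equals $\langle j\rangle$ for some $j$ with all $j_i\le J-eT$. Applying (a) to the monomials of $R(W)W^j$ gives

$$\sum_l\varrho_lS^\nu_{t+l}=0\qquad(0\le t\le2peK). \tag{4}$$

Keep the first $D$ terms of each sequence, and redefine all later terms by this recurrence. The terms with $t\le2peK$ do not change.

The relations (c)–(e) now hold for all $t\ge0$, because their two sides satisfy the recurrence and agree for $t<D$. The same is true of (b). Indeed, $t\mapsto S^\nu_{pt}$ satisfies a monic recurrence of order $D$, by Cayley–Hamilton applied to the $p$-th power of the companion matrix. So does $t\mapsto\sigma(S^\nu_t)$. Their difference satisfies a monic recurrence of order $2D$ and vanishes for $t<2D$.

The ring $O$ is finite, so the sequences have a common eventual period $p^lM$ with $p\nmid M$. By (b), $S^\nu_t=S^\nu_{p^{gn}t}$ for every $n$. Taking $n$ large shows that $S^\nu_{t+M}=S^\nu_t$ for all $t\ge1$. In a Galois ring containing $O$ and the $M$-th roots of unity, we can therefore write

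$$S^\nu_t=\sum_\alpha c^\nu_\alpha\,\alpha^t\qquad(t\ge0),$$

where $\alpha$ ranges over $0$ and the Teichmüller $M$-th roots of unity. Such expansions are unique by the Vandermonde determinant. Comparing coefficients in (b) gives $\sigma(c^\nu_\alpha)=c^\nu_\alpha$, so $c_\alpha^\nu\in\mathbb Z_r$.

By (f), $\sum_\alpha c^\emptyset_\alpha=c\ne0$. Fix $\alpha$ with $c^\emptyset_\alpha\ne0$, and let $C$ be any clause. By (c), there is $a$ with $z:=c^{C,a}_\alpha\ne0$. By (d),

$$z\alpha=\sum_i\beta_i\,c^{C,a,i}_\alpha\in O.$$

Thus $z(\sigma^g(\alpha)-\alpha)=0$. The difference of these two Teichmüller elements is not a unit, so they are equal and $\alpha\in O$.

Write $\alpha=\sum u_i\beta_i$. For each variable $i$ of $C$, equation (e) gives $zu_i=c_\alpha^{C,a,i}=za_i$, and so $u_i\equiv a_i\pmod p$. Hence the assignment encoded by $\alpha$ satisfies $C$. Since $\alpha$ does not depend on $C$, the formula is satisfiable.

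*General $r$.* For each maximal prime power $p^e\mid r$, take the system above and multiply its equations by $r/p^e$. Output the disjoint union of these systems, with long equations split. A $c$-solution reduces to a $(c\bmod p^e)$-solution of each part, and a nonzero $c$ is nonzero modulo some $p^e$. ∎

### 5.2 Systems on the Lines of a Grid

**Proposition 5.2.** *Fix $r$ and a sufficiently large constant $k$. In polynomial time one can construct an integer $h\ge s$ and a system in unknowns $z(u)\in\mathbb Z_r^{2k}$, $u\in[h]^k$, of the following form. Each axis-parallel line carries at most $4h$ equations, involving only its own points. Each line in direction $1$ has some marked scalar unknowns, and is called clean if they all vanish. Moreover:*

1. *if the formula is satisfiable, some $1$-solution has at most $h$ unclean lines;*
2. *otherwise, in every $c$-solution with $c\ne0$, at most a $1/s$-fraction of the lines in direction $1$ are clean.*

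*Proof.* A power of the graph in Fact 2.1 has nontrivial eigenvalues of absolute value at most $T^{-3}$ and degree at most $T^{j-3}$, for an absolute integer $j$. Apply Proposition 5.1 with $d=(k-1)j-5$, and put $h=T^j$. There are $h^{k-1}=T^{d+5}$ lines in direction $1$. Place the graph on these lines. Assign the equations to distinct lines, and likewise the marked variables.

On each line reserve one point, called a *slot*, for each variable of its equation. Reserve one more slot for each marked variable assigned to a neighbouring line. The first coordinate $z_0$ of $z$ holds the values of the slots. We impose each equation on its slots, and mark the slots of the second kind.

It remains to force all slots of a variable to be equal. Let $\pi$ be a permutation of $[h]^k$ that permutes the slots of each variable cyclically. A regular bipartite multigraph is a union of perfect matchings. Hence any permutation of $[h]\times Q$ is a product of three permutations, which change only the first, the second, and the first component respectively. By induction, $\pi=\pi_1\cdots\pi_{2k-1}$, where each factor changes one coordinate and each coordinate is used at most twice. We impose $z_t=z_{t-1}\circ\pi_t$ for $1\le t<2k$, and $z_{2k-1}=z_0$.

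If at most $T^3$ marked variables are nonzero, then at most $T^3T^{j-3}=h$ lines are unclean. If at least $T^d$ are nonzero, they occupy a set of lines of density at least $T^{-5}$. By the eigenvalue bound, the lines with no neighbour in this set have density at most $T^{-6}/T^{-5}\le1/s$. ∎

### 5.3 Testing on Planes

A *block game* consists of a set $X$ of points, a module $M=\mathbb Z_r^A$, and a multiset of equally large subsets $P\subseteq X$ called blocks. Every point lies in the same number of blocks. Each block carries a linear system in an unknown $f_P\in M^P$, whose $c$-solutions we call *$c$-labels*.

The *$c$-value* of the game is the maximum of $\Pr_{x,\,P\ni x}[f_P(x)=f(x)]$. Here $f:X\to M$ is arbitrary, some blocks receive $c$-labels $f_P$, and unlabelled blocks count as failures.

**Proposition 5.3.** *Fix $r$, $\delta_0>0$ and a sufficiently large constant $k$. In polynomial time one can construct a prime $n\ge s$ and a block game with $n^k$ points, with blocks of size $n^2$, and with $O(1)$ blocks through each point. Its systems have size at most $n^{b_0}$, for an absolute constant $b_0$. Moreover:*

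1. *if the formula is satisfiable, some $f:X\to M$ restricts to a $1$-label on all but an $n^{4-k}$-fraction of the blocks;*
2. *otherwise, the $c$-value is less than $\delta_0$ for every $c\ne0$.*

In this subsection, constants may depend on $r$, $k$ and $\delta_0$, and asymptotics refer to $s\to\infty$.

Take $h$ from Proposition 5.2 and a prime $n=\Theta(h\log h)$. Let $R=\mathbb Z_r[\zeta]/(1+\zeta+\dots+\zeta^{n-1})$. Since $\prod_{i=1}^{n-1}(1-\zeta^i)=n$ is a unit, differences of distinct powers of $\zeta$ are units. We read rational constants modulo $n$.

For a positive integer $C$, call a function from $\mathbb F_n^j$ to a free $R$-module *$C$-smooth* if it has the form

$$x\mapsto\sum_{a\in\mathbb Z^j,\ \|a\|_\infty\le C^2h}F_a\,\zeta^{\langle a,x\rangle/C}.$$

Call it *smooth* if this holds for a constant $C$. Put $\Delta=2C^2h=o(n)$. We use two properties.

- **(S1)** Smoothness is preserved by sums, products, and substitutions $x=x_0+Bx'$ with $B$ a fixed rational matrix. The new constant does not depend on $x_0$.
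- **(S2)** A $C$-smooth function of one variable is determined by its values at any $\Delta+1$ points, and these values can be arbitrary. A nonzero $C$-smooth function of $j$ variables vanishes on at most a $j\Delta/n$-fraction of the points.

The first is immediate. The second follows from the Vandermonde determinant and induction on $j$. We also need the following lemma, proved in Appendix A.

**Lemma 5.4.** *Fix $j\ge3$, $C$ and $\beta>0$, and let $n/h$ be large. Let $f$ be a function on $\mathbb F_n^j$, and let $\Omega\subseteq\mathbb F_n^j$ have density at least $\beta$. Suppose that on every hyperplane $\{x_i=a\}$ with $i\in\{1,2,3\}$, some $C$-smooth function of the other coordinates agrees with $f$ at all points of $\Omega$. Then some $C$-smooth function on $\mathbb F_n^j$ agrees with $f$ on a subset of $\Omega$ of density at least $\beta^2/300$.*

*Proof of Proposition 5.3.*

*Encoding the system.* By a *polynomial* we mean a polynomial over $R$ in $\zeta^{x_1},\zeta^{x_2},\dots$. For each direction $i$, write the equations of Proposition 5.2 on the line with remaining coordinates $u\in[h]^{k-1}$ as $A_i(u)z=b_i(u)$, padded to $4h$ rows. Interpolate $A_i$ and $b_i$ by polynomials of individual degree below $h$. Put $V(x)=\prod_{v\in[h]}(\zeta^x-\zeta^v)$.

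An *encoding* is a function $(Z,(Q_{ij})_{i\ne j})$ on $\mathbb F_n^k$, where $Z$ takes values in $R^{2k}$ and each $Q_{ij}$ in $R^{4h}$. Consider the line in direction $i$ with remaining coordinates $u\in\mathbb F_n^{k-1}$, and write $(u,v)$ for its point with $i$-th coordinate $v$. Its *line conditions* are

$$A_i(u)\,\big(Z(u,v)\big)_{v\in[h]}-c\,b_i(u)=\sum_{j\ne i}V(u_j)\,Q_{ij}(u,0), \tag{5}$$

and, if $i=1$ and $u\in[h]^{k-1}$, that the marked entries of $Z$ on this line vanish.

Given a $1$-solution, let $Z$ be its interpolation. With $c=1$, the left side of (5) is a polynomial of individual degree below $2h$ that vanishes on $[h]^{k-1}$. Dividing successively by the monic polynomials $V(u_j)$ leaves remainder zero, and provides smooth $Q_{ij}$ satisfying (5) everywhere. We call the result the *honest* encoding.

Conversely, suppose (5) holds for all $i$ and all $u\in[h]^{k-1}$. Then $Z$ restricts to a $c$-solution over $R$. Applying a $\mathbb Z_r$-linear map $R\to\mathbb Z_r$ that fixes $1$ gives a $c$-solution over $\mathbb Z_r$, and clean lines stay clean.

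*The game.* Fix an integer $L>4k/\delta_0$. Build a tree of rational subspaces, each with a fixed basis, rooted at $\mathbb Q^k$. A node of dimension at least $3$ has $L$ children: in its own coordinates, these are the kernels of $x_1+tx_2+t^2x_3$ for $t=1,\dots,L$. Any three of these forms are independent. The $L^{k-2}$ leaves have dimension $2$. The point set is $X=\mathbb F_n^k$, and the blocks are all cosets of all leaves.

A *frame* is a pair $(B,o)$. Here $B$ is an invertible matrix whose columns are basis vectors of leaves, and

$$o\in\{0\}\times\{0,h,\dots,(\lceil n/h\rceil-1)h\}^{k-1}.$$

The frame gives $X$ the coordinates $u$ defined by $x=B(o+u)$. There are at most $h$ frames. We choose $M$ so that a function $X\to M$ consists of one encoding for each frame, read in the coordinates of that frame.

By (S1), there is a constant $C_0$ such that honest encodings, in every frame, restrict to $C_0$-smooth functions on every block. A $c$-label of $P$ is a $C_0$-smooth function $P\to M$ that, for every frame, satisfies the line conditions of all its axis-parallel lines contained in $P$. Smoothness says that certain discrete Fourier coefficients over $R$ vanish. So all these requirements form a linear system over $\mathbb Z_r$, of size at most $n^{b_0}$.

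*Completeness.* Use the honest encoding in every frame. At most $h^2$ lines fail their conditions, and each lies in at most one block per leaf. Each leaf has $n^{k-2}$ blocks, so the fraction of failing blocks is at most $n^{4-k}$.

*Soundness.* Suppose that $f$ and the $c$-labels $f_P$, with $c\ne0$, achieve value at least $\delta_0$. Call a leaf *good at $x$* if its block through $x$ agrees with $f$ at $x$. Call an internal node good at $x$ if at least three of its children are.

If the root is not good, a random path from the root ends at a good leaf with probability at most $2k/L<\delta_0/2$. This is because the path must at some step pass from a node that is not good to a good child. Hence the root is good at a $\delta_0/2$-fraction of the points or more. At each such point there is a full ternary subtree all of whose leaves are good. There are only constantly many subtrees. So a single subtree $\mathcal T$ works at all points of a set $\Omega$ whose density is at least a positive constant.

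We process the nodes $S$ of $\mathcal T$, children before parents. At each node we shrink $\Omega$, keeping its density bounded below, so that on every coset of $S$ some smooth function agrees with $f$ at all points of $\Omega$. For leaves, the labels $f_P$ provide these functions. For an internal node, choose rational coordinates on $S$ whose first three are the forms defining its children in $\mathcal T$. Discard the cosets in which $\Omega$ has less than half its overall density, and apply (S1) and Lemma 5.4 in each remaining coset.

At the root we obtain a smooth $F:X\to M$ that agrees with $f$ on $\Omega$. Let $2\beta$ be a constant lower bound on the density of $\Omega$. For each leaf of $\mathcal T$, the set $\Omega$ has density at least $\beta$ in at least a $\beta$-fraction of its blocks. On each such block, $f_P=F|_P$ by (S2).

Each internal node is spanned by any two of its children, so the leaves of $\mathcal T$ span $\mathbb Q^k$. Choose an invertible $B$ with columns among their basis vectors. In every frame $(B,o)$ and every direction, the corresponding component of $F$ satisfies the line conditions on at least a $\beta$-fraction of the lines. Both sides of (5) are smooth in $u$, so (5) holds everywhere by (S2). Thus each of these frames yields a $c$-solution.

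As $o$ varies, the lines in direction $1$ with $u\in[h]^{k-1}$ cover all lines of $X$ parallel to the first column of $B$. There are at most $(2n/h)^{k-1}$ choices of $o$. So in some frame at least a $2^{1-k}\beta$-fraction of these lines are clean. By Proposition 5.2, the formula is satisfiable. ∎

### 5.4 Composition

We need a linear assignment tester over $\mathbb Z_r$. It is constructed in Appendix B.

**Lemma 5.5.** *For every $r$ there are $\kappa>0$ and a polynomial-time algorithm with the following behaviour. Its input is a homogeneous system over $\mathbb Z_r$ and a nonempty set $Y$ of its variables. Let $\mathcal C$ be the set of restrictions of solutions to $Y$. The output is a list of homogeneous equations in at most three variables each, over a superset of $Y$, such that:*

1. *every element of $\mathcal C$ extends to a solution;*
2. *every assignment violating a $\nu$-fraction of the list is, on $Y$, within relative Hamming distance $\nu/\kappa$ of $\mathcal C$.*

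**Proposition 5.6.** *For all $r$ and $0<\delta<1$ there are $\delta_0>0$ and $b,D$ with the following property. Take a block game in which the block size, the system sizes and the number of blocks through a point are at most $B$. In polynomial time one can construct a Linear Label Cover instance $\Psi$, with at most $|X|B^b$ edges and with width depending only on $r$ and $\delta$, such that:*

1. *if some $f$ restricts to a $1$-label on all but an $\varepsilon$-fraction of the blocks, then $\operatorname{val}_1(\Psi)\ge1-D\varepsilon$;*
2. *if $\operatorname{val}_c(\Psi)\ge\delta$, then the block game has $c$-value at least $\delta_0$.*

*Proof.* Put $\tau=\delta^2/300$, $\delta_0=\tau^2\delta^2/16$ and $D=\lceil8/\delta^2\rceil$. Take maps $H_\rho:M\to\mathbb Z_r^t$ from Lemma 2.3, with error $\delta_0$. Then choose, in this order, a small $\eta>0$, a large integer $a$, and a large integer $K$. All these depend only on $r$ and $\delta$.

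*Checks for one block.* For each $x\in P$ and each $\rho$, introduce an *output variable* $(x,\rho)$ with values in $\mathbb Z_r^t$. Introduce equally many scalar *weight variables*. Consider the following homogeneous system, in which $f_P$ and $c$ are also unknowns: $f_P$ is a $c$-label, each output $(x,\rho)$ equals $H_\rho f_P(x)$, and each weight variable equals $c$. Apply Lemma 5.5, with $Y$ consisting of the coordinates of the outputs and the weight variables.

A random *check* of $P$ is, with probability $1/3$ each:

- a random equation from the resulting list;
- the equation stating that a random weight variable equals $1$, which a $c$-labelling reads as $c$;
- an empty condition on a random output variable.

We count each output as a single variable, so a check has at most three variables. Let $\mu$ be the distribution of a random variable of a random check. The uniform distribution on outputs is at most $3\mu$ pointwise.

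For small $\eta$, Lemma 5.5 gives the following.

$(*)$ If an assignment $g$ violates at most an $\eta$-fraction of the checks, then there is a $c$-label $f_P$ with $g(x,\rho)=H_\rho f_P(x)$ for all but a $3(t+1)\eta/\kappa$-fraction of the outputs.

Indeed, the nearest element of $\mathcal C$ agrees with $g$ on most weight variables, so its weight is $c$.

*The instance.* A random vertex $u\in U$ consists of a uniform pair $(x,\rho)$, independent blocks $P_1,\dots,P_D$ through $x$, and for each $i$ a list $W_i$ of $K$ independent checks of $P_i$. Its label gives, for each $i$, an assignment $\sigma_i$ to the variables of $W_i$ and to the output $(x,\rho)$ of $P_i$. Its system says that $\sigma_i$ satisfies $W_i$, and that all $\sigma_i$ give $(x,\rho)$ the same value.

To sample an edge at $u$, choose a uniform $i$ and a sequence of $2a$ distinct random positions in $W_i$. Choose a random variable from each of these checks, obtaining $z_1,\dots,z_a,y_1,\dots,y_a$. Put $y_0=(x,\rho)$ and

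$$w=(z_1,\dots,z_a;\,y_0,y_1,\dots,y_a).$$

The other end of the edge is the pair consisting of $P_i$ and the *set* of entries of $w$. It is labelled by an assignment to that set, which must agree with $\sigma_i$.

The bounds on width and size are immediate. For item 1, extend the outputs $H_\rho f(x)$ to an assignment satisfying all checks, in every block where $f$ is a $1$-label. Each $P_i$ is a uniform block, so all $D$ blocks of $u$ are of this kind with probability at least $1-D\varepsilon$.

*Decoding.* Fix a $c$-labelling of value at least $\delta$, and fix a block $P$. Let $F(w)$ be the label of the set of entries of $w$, chosen arbitrarily if that set is not a vertex. It does not depend on the order of the entries.

In the *ideal* distribution, all entries of $w$ are independent samples from $\mu$. The actual distribution, given $P_i=P$, differs only in that $y_0$ is a uniform output. So it is at most $3$ times the ideal one.

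Call $(z_1,\dots,z_a)$ the *anchor* of $w$. The *class* $\alpha$ of $w$ is its anchor together with the values of $F(w)$ on the anchor. Under the ideal distribution, and conditioning on the anchor of $\alpha$, define

$$m_\alpha=\Pr[\text{class }\alpha],\qquad m_\alpha(y,j)=\Pr[\text{class }\alpha\text{ and }F(w)(y_0)=j\mid y_0=y],$$

and put $m_\alpha(y)=\sum_jm_\alpha(y,j)$. Let $g_\alpha(y)$ be a value $j$ maximising $m_\alpha(y,j)$.

Call $\alpha$ *heavy* if $m_\alpha\ge\tau$, and *light* otherwise. Each anchor has at most $1/\tau$ heavy classes. Call $\alpha$ *faulty* if $g_\alpha$ violates more than an $\eta$-fraction of the checks. If $\alpha$ is not faulty, let $f_\alpha$ be the $c$-label provided by $(*)$.

We need two estimates. The first is that, under the ideal distribution, for each $0\le l\le a$,

$$\Pr[\alpha\text{ is heavy and }F(w)(y_l)\ne g_\alpha(y_l)]\le(\tau a)^{-1/2}. \tag{6}$$

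By symmetry take $l=0$. Sample two tuples that share the anchor and $y_0$, and are otherwise independent. The probability that their labels differ at $y_0$ and at no other shared position is at most $1/(a+1)$, because the $a+1$ shared positions are exchangeable. Put $e_\alpha(y)=m_\alpha(y)-\max_jm_\alpha(y,j)$. The same probability equals

$$\mathbb E\sum_\alpha\sum_{j\ne j'}m_\alpha(y,j)\,m_\alpha(y,j')\ \ge\ \mathbb E\sum_\alpha e_\alpha(y)^2,$$

where the expectation is over the anchor and $y\sim\mu$, and $\alpha$ runs over the classes with that anchor. The left side of (6) is $\mathbb E\sum_{\alpha\text{ heavy}}e_\alpha(y)$. Cauchy–Schwarz now gives (6).

The second estimate is that, for each anchor,

$$\sum_{\alpha\text{ light}}\mathbb E_{y\sim\mu}\,m_\alpha(y)^2\le\tau+1/a. \tag{7}$$

The indicator of class $\alpha$ is a symmetric function of the independent entries $y_0,\dots,y_a$. The functions $m_\alpha(y_l)-m_\alpha$ are its projections onto mutually orthogonal subspaces. Hence $(a+1)\operatorname{Var}_ym_\alpha(y)\le m_\alpha$. Adding $m_\alpha^2\le\tau m_\alpha$ and summing proves (7).

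*Four bad events.* We now sample an actual edge, and bound the probability that it is satisfied and one of the following holds.

1. *The class is light.* Condition on $u$, on $i$, and on the choices producing the anchor. Complete these to an edge twice, independently. The two sets of new positions are disjoint except with probability $a^2/(K-a)$. Given disjointness, the two tuples share the anchor and $y_0$, and are otherwise independent. If both edges are satisfied, the tuples have the same class. By (7) and Cauchy–Schwarz, the event has probability at most $\big(3\tau+3/a+a^2/(K-a)\big)^{1/2}\le\delta/8$.

2. *The class is heavy and $F(w)(y_0)\ne g_\alpha(y_0)$.* By (6), this has probability at most $3(\tau a)^{-1/2}$.

3. *The class is heavy and faulty.* Fix the anchor and the positions it came from. By Chebyshev's inequality, except with probability $4/(\tau\eta(K-a))$, every heavy faulty class with this anchor has $g_\alpha$ violating at least an $\eta/2$-fraction of the other checks in $W_i$. Assume this, and fix $u$. On a satisfied edge, the class $\alpha$ is determined by $\sigma_i$ and the anchor. Every check violated by $g_\alpha$ contains a variable on which $g_\alpha$ and $\sigma_i$ differ. So, if $\alpha$ is heavy and faulty, the number of $l\ge1$ with $\sigma_i(y_l)\ne g_\alpha(y_l)$ has mean at least $\eta a/6$. Its variance is at most its mean, since positions are drawn without replacement. It is therefore at least $\eta a/12$, except with probability $24/(\eta a)$. On a satisfied edge, $F(w)$ then differs from $g_\alpha$ at that many entries. By (6) and Markov's inequality, this has probability at most $36\eta^{-1}(\tau a)^{-1/2}$.

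4. *The class is heavy and not faulty, but $g_\alpha(y_0)\ne H_\rho f_\alpha(x)$.* Given the block, $y_0$ is independent of the anchor. By $(*)$ and a union bound over the heavy classes, this has probability at most $3(t+1)\eta/(\kappa\tau)$.

Our choice of $\eta$, $a$ and $K$ makes the total at most $\delta/2$. So with probability at least $\delta/2$ the edge is *decoded*: its class $\alpha$ is heavy and not faulty, and $\sigma_i(x,\rho)=H_\rho f_\alpha(x)$.

*Labelling the blocks.* Sample two independent edges at the same $u$. With probability at least $\delta^2/4-1/D\ge\delta^2/8$, both are decoded and they use different indices $i$. In that case their classes satisfy $H_\rho f_\alpha(x)=H_\rho f_{\alpha'}(x)$. Given that the indices differ, the two blocks are independent blocks through $x$, with independent anchors.

Now let every block sample an anchor, select each of its heavy classes with probability $\tau$, and take the label $f_\alpha$ if the selected class is not faulty. Run this procedure twice, independently, to get labels $f_P$ and $f'_P$. For independent blocks $P,P'$ through a uniform $x$,

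$$\Pr[H_\rho f_P(x)=H_\rho f'_{P'}(x)]\ge\tau^2\delta^2/8=2\delta_0.$$

The seed $\rho$ is independent of the labels, so $\Pr[f_P(x)=f'_{P'}(x)]\ge\delta_0$. Fix the best outcomes of the two runs, and set $f(x)=f'_{P'}(x)$ for the best $P'$ through $x$. This gives $c$-value at least $\delta_0$. ∎

*Proof of Theorem 3.4.* Assume $\delta<1$, and take $\delta_0,b,D$ from Proposition 5.6. Choose a sufficiently large $k\ge(b_0b+5)/\gamma$. Apply Proposition 5.3, and then Proposition 5.6 with $B=n^{b_0}$. The instance has at most $N=n^{k+b_0b}$ edges. If the formula is satisfiable, then

$$1-\operatorname{val}_1(\Psi)\le Dn^{4-k}\le n^{5-k}\le N^{\gamma-1}.$$

Otherwise $\operatorname{val}_c(\Psi)<\delta$ for every $c\ne0$. ∎

## 6 CSPs of Unbounded Width

Let $A$ be the universe of $\Gamma$. We use two known results.

First, if $\Gamma$ has bounded width, a polynomial-time algorithm satisfies a $(1-g(\varepsilon))$-fraction of any $(1-\varepsilon)$-satisfiable instance, where $g(\varepsilon)\to0$ as $\varepsilon\to0$ [BK16].

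Second, if $\Gamma$ does not have bounded width, its polymorphisms admit a minion homomorphism to the idempotent affine operations over $\mathbb Z_p$, for some prime $p$ [BK14, BOP18]. Explicitly, each polymorphism $f:A^D\to A$ receives a vector $\xi(f)\in\mathbb Z_p^D$ with entries summing to $1$. If $\pi:D\to E$ and $f'(a)=f(a\circ\pi)$, then $\xi(f')_j=\sum_{\pi(d)=j}\xi(f)_d$.

*Proof of Theorem 3.3.* Item 1 follows from the first result. For item 2, take an instance from Theorem 3.1 over $\mathbb Z_p$, with exponent $\gamma/2$, with $\delta=1/4$, and with $m$ equations. We use the standard polymorphism gadget.

Give each variable $x$ a table $f_x$ indexed by $A^{\mathbb Z_p}$. Give each equation $e$, with solution set $D_e\subseteq\mathbb Z_p^3$, a table $f_e$ indexed by $A^{D_e}$. Add the constraints stating that $f_e$ is a polymorphism. Their number $C$ is the same constant for every $e$.

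For each variable $x$ of $e$, identify $f_e(a\circ\pi_x)$ with $f_x(a)$, where $\pi_x$ is the coordinate projection. For each element of $A$, identify the corresponding constant entries of all tables. Any two coordinates are independent on $D_e$, so nonconstant entries of distinct tables $f_x$ remain distinct.

An assignment violating $E$ equations gives, by using projections as tables, an assignment violating at most $CE$ constraints. Conversely, given tables, assign $x$ the value $\sum_jj\,\xi(f_x)_j$ whenever $f_x$ is a polymorphism. If all constraints of $e$ hold, its three variables receive the coordinates of $\sum_{d}\xi(f_e)_d\,d\in D_e$, so $e$ is satisfied.

Thus, out of $Cm$ constraints, at most $Cm^{\gamma/2}\le(Cm)^\gamma$ need be violated in the satisfiable case, and at least $m/4$ are violated otherwise. Take $\eta=1/(4C)$. ∎

## A Proof of Lemma 5.4

Put $\beta_1=\beta/12$. Consider the hyperplanes in the statement and their pairwise intersections. They form six partitions of the space. Whenever $\Omega$ has positive density below $\beta_1$ in one of these flats, delete its points in that flat. This removes density at most $6\beta_1=\beta/2$ in total. Call a hyperplane *active* if it still meets $\Omega$.

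Denote the hyperplanes of the three directions by the letters $a$, $b$, $c$ respectively. Call two hyperplanes of different directions *compatible* if their smooth functions agree on their intersection. By (S2), they are compatible whenever the intersection meets $\Omega$. So an active hyperplane is compatible with at least $\beta_1n$ active hyperplanes in each other direction.

Applying (S2) in the third coordinate gives one more rule.

$(\dagger)$ Two hyperplanes of different directions are compatible if both are compatible with more than $\Delta$ common hyperplanes of the third direction.

Hence at most $3\Delta n^2$ triples $(a,b,c)$ have exactly two compatible pairs. Call a hyperplane *typical* if it lies in at most $(\Delta/n)^{1/2}n^2=o(n^2)$ such triples. All but $o(n)$ hyperplanes are typical.

Choose an active typical $b_0$, and let $\mathcal Z$ be the set of hyperplanes $c$ compatible with it. Then $|\mathcal Z|\ge\beta_1n$. Let $\mathcal A$ be the set of active $a$ compatible with at least $5/6$ of $\mathcal Z$. Since $b_0$ is typical, $\mathcal A$ contains all but $o(n)$ of the active $a$ compatible with $b_0$. So $|\mathcal A|\ge\beta_1n/2$.

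Choose a typical $a_0\in\mathcal A$. Let $\mathcal B$ be the set of $b$ compatible with at least $2/3$ of $\mathcal Z$. Since $a_0$ is typical, $\mathcal B$ contains all but $o(n)$ of the $b$ compatible with $a_0$. So $|\mathcal B|>\Delta$. Any $a\in\mathcal A$ and $b\in\mathcal B$ are both compatible with at least half of $\mathcal Z$, and so with each other by $(\dagger)$.

Interpolate in $x_1$ the functions on $\Delta+1$ hyperplanes of $\mathcal A$. This gives a $C$-smooth function $F$ on $\mathbb F_n^j$. By (S2) in $x_1$, it equals the given function on every hyperplane of $\mathcal B$. By (S2) in $x_2$, it then equals the given function on every hyperplane of $\mathcal A$. So $F$ agrees with $f$ on a subset of $\Omega$ of density at least $\beta_1^2/2\ge\beta^2/300$. ∎

## B Proof of Lemma 5.5

We follow Dinur's gap amplification [Din07], with walks of random length as in [RS07] and dummy queries as in [GM07]. We check that every step is linear over $\mathbb Z_r$. Implicit constants depend only on $r$, unless they carry the subscript $t$.

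Write each equation with exactly three *slots*, allowing zero coefficients. Call a list of $m\ge|Y|$ equations an *$\varepsilon$-tester* if it satisfies the lemma with $\varepsilon$ in place of $\kappa$. Splitting and padding the input gives a $(1/m)$-tester.

We show that, for every constant $t$, an $\varepsilon$-tester yields an $\Omega(\min(1,t\varepsilon))$-tester with $O_t(m)$ equations. For a large constant $t$, this doubles $\varepsilon$ until it reaches a positive constant. So $O(\log m)$ rounds prove the lemma. In each step below, the intended labels show that solutions extend, so we discuss only soundness.

*A constraint graph.* For each $y\in Y$, add $\lceil m/|Y|\rceil$ *dummy* equations $0y+0y+0y=0$. These make up between $1/2$ and $2/3$ of the list. Make each equation a vertex, to be labelled by values for its three slots that satisfy it. On the slots of each variable, place the graph of Fact 2.1, with edges demanding equal values. Place one more such graph on all the vertices, with no demands. The result is $4d_0$-regular, with nontrivial eigenvalues of absolute value at most $7/8$.

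Suppose a labelling $\tau$ violates a $\theta$-fraction of the edges. Give each variable its most frequent slot value, and call this assignment $\sigma$. By expansion, only an $O(\theta)$-fraction of the slots disagree with $\sigma$. So $\sigma$ violates an $O(\theta)$-fraction of the tester, and $\sigma|_Y$ is within $O(\theta/\varepsilon)$ of $\mathcal C$.

*Powering.* A *reference walk* is a random walk whose length is uniform in $\{1,\dots,2r^3t\}$. Each vertex now holds an *opinion* on the label of every vertex within distance $(2r^3+1)t$. We perform two tests.

- *Walk test.* Take a random walk $v_0,\dots,v_t$. Let $w,w'$ be the ends of reference walks from $v_0,v_t$. Check, for each $j$, that the opinion of $w$ on $v_{j-1}$ and the opinion of $w'$ on $v_j$ satisfy the $j$-th edge.
- *Input test.* Take a random dummy vertex $v$, belonging to $y\in Y$, and the end $w$ of a reference walk from $v$. Check that $y$ equals the first slot in the opinion of $w$ on $v$.

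Let $\tau(v)$ be the most likely opinion on $v$ at the end of a reference walk from $v$. It has probability at least $r^{-3}$. Define $\theta$ and $\sigma$ from $\tau$ as above.

Condition on the $j$-th edge of the walk test. Then $w$ and $w'$ are independent. Each is within total variation distance $1/(2r^3)$ of the end of a reference walk from the corresponding endpoint. So both opinions agree with $\tau$ with probability at least $1/(4r^6)$.

Let $Z$ count the $j$ for which this happens and $\tau$ violates the $j$-th edge. Then $\mathbb EZ=\Omega(t\theta)$. Two edges that are $i\ge1$ steps apart are both violated with probability at most $\theta^2+(7/8)^{i-1}\theta$. Hence $\mathbb EZ^2=O(t\theta+t^2\theta^2)$, and the walk test rejects with probability at least $\Pr[Z>0]=\Omega(\min(1,t\theta))$.

Suppose both tests reject with probability at most $\nu$. The input test shows that the values on $Y$ are within $O(\nu+\theta)$ of $\sigma|_Y$. The walk test shows that $\nu=\Omega(1)$ or $\theta=O(\nu/t)$. In either case, the values on $Y$ are within $O(\nu+\nu/(t\varepsilon))$ of $\mathcal C$.

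*Returning to three variables.* Each instance $e$ of a test is a homogeneous linear condition on two labels, where an input variable counts as its own label. Let $M_e$ be the module of accepted pairs. Its size is $O_t(1)$.

Introduce a variable $[w,\ell]$ for each linear form $\ell$ on the labels of $w$, and a variable $[e,\ell]$ for each $\ell\in M_e^*$. For $y\in Y$, let $[y,\ell]$ stand for the term $\ell(y)$. Replace $e$ by three equally weighted families of equations:

$$[e,\ell]+[e,\ell']=[e,\ell+\ell'],\qquad\text{and}\qquad [w,\ell]+[e,\ell']=[e,\ell\circ\pi_w+\ell']\ \text{ for each end }w,$$

where $\pi_w$ is the projection from $M_e$. Decode each $w$ to the label whose table of linear forms is nearest to $[w,\cdot]$.

Suppose less than $1/100$ of each family fails. By Fact 2.2, $[e,\cdot]$ is within $1/50$ of the table of some $\xi\in M_e$. Then $[w,\cdot]$ is within $1/20$ of the table of $\pi_w\xi$. Distinct tables differ on at least half of their entries, so $w$ decodes to $\pi_w\xi$, and $e$ is satisfied.

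This step therefore loses only an absolute constant factor in soundness. Finally, repeat equations so that each test keeps its own distribution and accounts for at least a quarter of the list. This takes $O_t(m)$ equations in all. ∎
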